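\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{introthm}[intro]{Theorem}
\newtheorem{introquestion}[intro]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[2]{\par\addvspace{\medskipamount}\noindent\textit{#1. #2.}\enspace\ignorespaces}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\lotimes}{\otimes^{\mathsf L}}
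\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}

\title[Finite projective dimension over normal rings]{Intersections of modules of finite projective dimension over normal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ and $N$ be modules of finite projective dimension over a
$d$-dimensional local ring, with supports meeting only in the closed
point. KC showed that $\dim M+\dim N$ can exceed $d$. We determine
the dimensions for which this happens: the only restriction is that
both be at most $d-2$. Every permitted pair of dimensions occurs over
a normal complete intersection, and also over a Gorenstein isolated
singularity.

We then construct two such modules, of complementary dimensions and
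with negative intersection multiplicity, over an isolated hypersurface
singularity of dimension four. For graded complete intersections of
codimension $c\geq2$ and supports lying in disjoint cones, we prove
the sharp bound $\dim M+\dim N\leq d+c-2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d$, and let $M$
and $N$ be nonzero finitely generated modules whose supports have only
$\m$ in common. When $R$ is regular, a theorem of Serre \cite{Ser} gives
\[
 \dim M+\dim N\leq d.
\]
Peskine and Szpiro \cite{PS1} conjectured that regularity of $R$ can be
traded for finite projective dimension of $M$. Ma \cite{Ma} recently
disproved this. KC \cite[Theorem~A]{KC} then showed that finite
projective dimension of both modules is not enough either, by finding
two three-dimensional modules over a reduced Cohen--Macaulay ring of
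dimension five.

Both constructions glue two rings along a common quotient and use the
module of Dutta, Hochster, and McLaughlin \cite{DHM}. The resulting
spectra are reducible and singular in codimension one. At the end of
\cite[Section~4]{KC}, KC asks whether the dimension inequality, or
positivity of the intersection multiplicity, can fail for two modules
of finite projective dimension over a complete intersection or over an
isolated singularity. We show that all four failures occur.

Our modules have a different source. Suppose that $R$ is
Cohen--Macaulay, that $G$ has finite projective dimension on the
punctured spectrum, and that $z$ is a nonzerodivisor on $G$. The class
of $G/zG$ in the Grothendieck group of the punctured spectrum is zero.
In Section~\ref{sec:extension} we deduce that $G/zG$ agrees, away from
$\m$, with a module of finite projective dimension. Thus finite
projective dimension costs only one dimension of support.

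The tool is the localization theorem of Thomason and Trobaugh
\cite{TT}. Levine \cite{Le}, Roberts and Srinivas \cite{RS}, and
Kurano \cite{Ku} used $K$-theoretic localization to produce modules of
finite length and finite projective dimension. Here we apply it to
supports of positive dimension.

\subsection{The possible dimensions}

Fix an algebraically closed field $k$ of any characteristic. All our
examples are $k$-algebras.

\begin{introthm}\label{thm:range}
Let $a,b,d$ be nonnegative integers with $a+b>d$. The following are
equivalent.
\begin{enumerate}[\rm(1)]
\item Some Noetherian local ring of dimension $d$ has modules $M,N$ of
finite projective dimension, with $\dim M=a$ and $\dim N=b$, whose
supports meet only in the closed point.
\item $a\leq d-2$ and $b\leq d-2$.
\item A pair as in {\rm(1)} exists over a normal complete intersection
domain of dimension $d$ and codimension $d-2$.
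\item A pair as in {\rm(1)} exists over a normal Gorenstein domain of
dimension $d$ with an isolated singularity.
\end{enumerate}
\end{introthm}

In particular, the largest value of $\dim M+\dim N-d$ is $d-4$ for
every $d\geq5$. The example in \cite{KC} is the case $(a,b,d)=(3,3,5)$
of (1), and its tensor powers give the excess $d/5$.

The ring in (4) is a cone over $\PP^1\times\PP^{d-2}$. The ring in (3)
is cut out by $d-2$ general bilinear forms in two sets of $d-1$
variables. In each case the spectrum contains two divisors that meet
only at the vertex, and we place one module on each. The complete
intersection is singular along a subset of codimension two in each
divisor. Most of the work there lies in carrying a module across this
subset without leaving the divisor.

\subsection{A negative multiplicity on a hypersurface}

If $M$ has finite projective dimension, put
\[
 \chi^R(M,N)=\sum_{i\geq0}(-1)^i\ell\bigl(\Tor_i^R(M,N)\bigr).
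\]
For a hypersurface containing a field, Hochster \cite{Ho} proved the
dimension inequality. If $N$ also has finite projective dimension,
then $\chi^R(M,N)=0$ when $\dim M+\dim N<d$, by Roberts \cite{Ro} and
Gillet--Soul\'e \cite{GS}. The remaining one of Serre's three
properties is that $\chi^R(M,N)>0$ when $\dim M+\dim N=d$. It fails
even when the singularity is isolated.

\begin{introthm}\label{thm:negative}
Let $m\geq4$ be an integer that is nonzero in $k$. The ring
\[
 R=\frac{k[[x_1,x_2,x_3,y_1,y_2]]}
 {\bigl(x_1x_2x_3+x_1^m+x_2^m+x_3^m+y_1y_2(y_1+y_2)\bigr)}
\]
is a four-dimensional isolated hypersurface singularity. It has
two-dimensional modules $M,N$ of finite projective dimension such that
$\Supp M\cap\Supp N=\{\m\}$ and
\[
 \chi^R(M,N)=3m(6-m).
\]
\end{introthm}

The multiplicity is negative for $m\geq7$. Each support is a union of
smooth surfaces. We write the cycle of $M$ as a difference of complete
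intersections and find that the subtracted terms contribute more.

\subsection{The role of the codimension}

Let $R$ be a complete intersection of codimension $c\geq1$ containing
a field. After completion it is a quotient of finite projective
dimension of a hypersurface of dimension $d+c-1$. If $M$ has finite
projective dimension, Hochster's theorem therefore gives
\begin{equation}\label{eq:hochster}
 \dim M+\dim N\leq d+c-1.
\end{equation}
See Dao \cite[Section~8]{Dao}, where the Peskine--Szpiro conjecture for
complete intersections is recorded as Question~8.5. We show that
\eqref{eq:hochster} cannot be improved.

Suppose that $R$ is the localization of a standard graded ring at its
irrelevant ideal. We say that $M$ and $N$ \emph{lie in disjoint cones}
if they are annihilated by homogeneous ideals whose sum is
$\m$-primary. The modules themselves need not be graded.

\begin{introthm}\label{thm:codim}
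Let $c\geq1$.
\begin{enumerate}[\rm(1)]
\item Let $R$ be the localization at the irrelevant ideal of a standard
graded complete intersection of dimension $d$ and codimension $c$. Let
$M,N$ be nonzero modules of finite projective dimension lying in
disjoint cones. If $c=1$ and $\dim M+\dim N=d$, then $\chi^R(M,N)>0$.
If $c\geq2$, then
\[
 \dim M+\dim N\leq d+c-2.
\]
\item For every $c\geq2$ this bound is attained over a normal domain.
Over the same ring, equality holds in \eqref{eq:hochster} for a pair in
which $M$ has finite projective dimension.
\end{enumerate}
\end{introthm}

Theorem~\ref{thm:negative} shows that the positivity statement in (1)
does not extend to arbitrary hypersurfaces. We have not decided whether
the bound $d+c-2$ holds for arbitrary complete intersections. Nor have
we combined (3) and (4) of Theorem~\ref{thm:range} in a single ring.

\begin{introquestion}
Let $M$ and $N$ both have finite projective dimension. Does
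$\dim M+\dim N\leq d$ hold over every complete intersection of
codimension two? Does it hold over every complete intersection with an
isolated singularity?
\end{introquestion}

\section{Extending modules across small closed sets}\label{sec:extension}

Modules are finitely generated, complexes are graded homologically, and
$\Sigma$ denotes the shift. The \emph{dimension} of a prime $\p$ of $R$
is $\dim R/\p$. A complex $P$ \emph{is a module at} $\p$ if
$\H_i(P)_\p=0$ for $i\neq0$. The locus where a module has finite
projective dimension is open, and the module is a perfect complex on it.

For a Noetherian scheme $X$, let $K_0(X)$ be the Grothendieck group of
perfect complexes. Let $K_0^W(X)$ be that of perfect complexes
supported in a closed set $W$. For an open set $O\subseteq X$ with
complement $Y$, we use two results of Thomason and Trobaugh
\cite[Proposition~5.2.2 and Theorem~5.1]{TT}.
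\begin{enumerate}[(T1)]
\item A perfect complex on $O$ is isomorphic in the derived category
to the restriction of a perfect complex on $X$ if and only if its class
lies in the image of $K_0(X)\to K_0(O)$.
\item If $Y\subseteq W$, then
$K_0^Y(X)\to K_0^W(X)\to K_0^{W\cap O}(O)$ is exact.
\end{enumerate}
These results produce complexes. Our task is to turn them into modules.

\subsection{The closed point}

Roberts and Srinivas \cite[Proposition~2]{RS} use Koszul complexes to
pass from perfect complexes of finite length homology to modules. We
adapt their device to the case where $\H_0$ has arbitrary dimension.

\begin{lemma}\label{lem:local}
Let $(S,\n)$ be a Cohen--Macaulay local ring of dimension $h\geq1$ with
system of parameters $t_1,\dots,t_h$. Let $\mathcal K$ be the smallest
triangulated subcategory of $D(S)$ containing $S/(t_1,\dots,t_h)$. If
$P$ is a perfect complex that is a module on the punctured spectrum
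$U$, then $P$ is joined to a module of finite projective dimension by a
finite zigzag of morphisms whose cones lie in $\mathcal K$.
\end{lemma}

\begin{proof}
Put $I_n=(t_1^n,\dots,t_h^n)$, $K_n=S/I_n$, and
$(-)^*=\mathbf R\!\Hom_S(-,S)$. The module $K_n$ has a free resolution
of length $h$ and a finite filtration with quotients $K_1$. Hence
$K_n$, its dual $K_n^*\simeq\Sigma^{-h}K_n$, and $P\lotimes_SK_n$ all
lie in $\mathcal K$. For any complex $C$, the standard description of
local cohomology gives
\begin{align}
 \varinjlim_n\Hom_{D(S)}(\Sigma^iK_n,C)
   &\cong\H_i(\mathbf R\Gamma_\n C),\label{eq:lc}\\
 \varinjlim_n\Hom_{D(S)}(P\lotimes_SI_n,C)
   &\cong\Hom_{D(U)}(P|_U,C|_U).\label{eq:deligne}
\end{align}
Suppose that $\H_i(C)$ is finitely generated and $\H^{-i}(U,C)=0$. Then
\eqref{eq:lc} provides a morphism $\Sigma^iK_n^{\oplus r}\to C$ that is
surjective on $\H_i$.

\step{I}{Removing the negative homology}
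Let $E=\H_0(P)$, so that $P|_U\simeq E|_U$. By \eqref{eq:deligne} we may
replace $P$ by some $P\lotimes_SI_n$ and assume that this isomorphism
comes from a morphism $P\to E$. Its cone $C$ is acyclic on $U$.

Suppose that the lowest nonzero homology of $C$ is in degree $s\leq0$.
Choose $\Sigma^sK_n^{\oplus r}\to C$ surjective on $\H_s$. Its cone
$C'$ has homology only in degrees greater than $s$. If $P'$ is the
fibre of $E\to C'$, the octahedral axiom gives a triangle
\[
 P\longrightarrow P'\longrightarrow\Sigma^sK_n^{\oplus r}\longrightarrow.
\]
Replace $P$ by $P'$ and repeat until $\H_i(C)=0$ for $i\leq0$. Then
$\H_i(P)=0$ for $i<0$, so $P$ is represented by a finite free complex
in degrees $0,\dots,p$ for some $p$.

\step{II}{Shortening the complex}
Suppose that $p>h$. On $U$, the cohomology sheaves of $P^*$ are
$\mathcal Ext^q(E,\OO)$. By the Auslander--Buchsbaum formula the $q$th
one vanishes at primes of height less than $q$, so its support in $U$
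has dimension at most $h-1-q$. Grothendieck vanishing gives
$\H^i(U,P^*)=0$ for $i\geq h$.

There is therefore a morphism $\Sigma^{-p}K_n^{\oplus r}\to P^*$ that is
surjective on $\H_{-p}$. Since $-p+h+1\leq0$, its cone $C$ is
represented by a finite free complex in degrees $-p,\dots,0$. Moreover
$\H_{-p}(C)=0$. Thus $C^*$ is represented by a finite free complex in
degrees $0,\dots,p-1$, and the cone of $C^*\to P$ lies in $\mathcal K$.
Replace $P$ by $C^*$ and repeat until $p\leq h$.

Now $P$ has length at most the depth of $S$, and its positive homology
has finite length. By the acyclicity lemma \cite{PS1}, it is a free
resolution of $\H_0(P)$.
\end{proof}

\begin{corollary}\label{cor:punctured}
Let $(R,\m)$ be a Cohen--Macaulay local ring of positive dimension with
punctured spectrum $U$.
\begin{enumerate}[\rm(1)]
\item If $E$ has finite projective dimension on $U$ and $[E]=0$ in
$K_0(U)$, there is a module $M$ of finite projective dimension with
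$M|_U\cong E|_U$.
\item If $G$ has finite projective dimension on $U$ and $\dim G\geq2$,
there is a module $M$ of finite projective dimension with
$\Supp M\subseteq\Supp G$ and $\dim M=\dim G-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), extend $E|_U$ to a perfect complex by (T1) and apply
Lemma~\ref{lem:local}. For (2), choose $z\in\m$ outside the nonmaximal
associated primes of $G$. The sequence $0\to G\to G\to G/zG\to0$ is
exact on $U$, so (1) applies to $E=G/zG$.
\end{proof}

\begin{example}
Let $R$ be the localization at the origin of
\[
 k[x_1,x_2,y_1,y_2,y_3]/(x_1y_1+x_2y_2,\ x_1y_2+x_2y_3).
\]
Where $(x_1,x_2)\neq0$, the two equations are independent linear forms
in the $y_i$. Thus $R$ is a three-dimensional complete intersection,
regular away from its component $\V(x_1,x_2)$. Applying
Corollary~\ref{cor:punctured} to $G=R/(y_1,y_2,y_3)$ gives a
one-dimensional module of finite projective dimension whose support
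meets this component only at the origin. In the terminology of
\cite{KC}, it has unbalanced support. So the Peskine--Szpiro conjecture
already fails for a complete intersection of dimension three and
codimension two.
\end{example}

\subsection{Closed sets of positive dimension}

At a nonmaximal prime, Lemma~\ref{lem:local} changes the class of a
complex by a multiple of a Koszul class. The result need not extend to
the whole spectrum. The following condition lets us cancel that class
by adding a module.

\begin{definition}\label{def:accessible}
Let $D\subseteq\Spec R$ be closed. A prime $\p\in D$ of dimension
$j\geq1$ is \emph{accessible in $D$} if there are a prime
$\rr\subset\p$ of dimension $j+1$ lying in $D$ and an $\rr$-primary
ideal $J$ such that
\begin{enumerate}[(a)]
\item $JR_\p$ is generated by a regular sequence, and
\item $R_\q$ is regular for every prime $\q\supseteq\rr$ of dimension
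at least $j$ other than $\p$.
\end{enumerate}
\end{definition}

We work down through the dimensions, as in Balmer's filtration of
perfect complexes by supports \cite{Bal}.

\begin{proposition}\label{prop:extend}
Let $R$ be a Cohen--Macaulay local ring of positive dimension, let
$D\subseteq X=\Spec R$ be closed and nonempty, and let $j\geq0$. Assume
that all primes in $D$ of dimensions $1,\dots,j$ are accessible in $D$.
Let $P$ be a perfect complex supported in $D$ that is a module at every
prime of dimension greater than $j$. Then there is a module $M$ of
finite projective dimension, supported in $D$, with $M_\q\simeq P_\q$
for every prime $\q$ of dimension greater than $j$.
\end{proposition}

\begin{proof}
We use induction on $j$. The case $j=0$ is Lemma~\ref{lem:local}. Let
$j\geq1$. There are finitely many primes of dimension $j$ at which $P$
is not a module; call them \emph{bad}, and let $\p$ be one of them. It
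suffices to replace $P$ by a perfect complex supported in $D$ which has
fewer bad primes and is unchanged at primes of dimension greater than
$j$. Call an open set \emph{large} if its complement lies in $D$ and
has dimension less than $j$.

\step{I}{A relation between two modules}
Take $\rr$ and $J$ as in Definition~\ref{def:accessible}. Choose
$z\in\p\setminus\rr$ and set $L=R/(J,z)$. Then $\dim L=j$, and $L_\p$
is the quotient of $R_\p$ by a system of parameters. By (a) and (b),
$R/J$ has finite projective dimension on a large open set $O$. Since
$z$ is a nonzerodivisor on $R/J$, we have $[L]=0$ in $K_0(O)$.

Shrink $O$, keeping it large, so that the irreducible components of
$\Supp L$ are disjoint in $O$. Then $L|_O=K\oplus L'$, where $K$ is
supported on $\V(\p)$ and $L'$ on the other components. Thus
\begin{equation}\label{eq:relation}
 [K]+[L']=0\quad\text{in }K_0(O).
\end{equation}

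\step{II}{The modification at $\p$}
The complex $P_\p$ is a module on the punctured spectrum of $R_\p$.
Lemma~\ref{lem:local} joins it to a module by a zigzag whose cones are
built from $K_\p$ by finitely many shifts and cones. These finitely
many data spread out to an affine neighbourhood $V\subseteq O$ of $\p$,
with cones built from $K|_V$.

Remove $\V(\p)\setminus V$ from $O$, which remains large. The cones are
now supported on a closed subset of $O$ contained in $V$. By excision
they extend by zero to $O$, and so do morphisms into or out of them.
The zigzag therefore extends to $O$. It ends in a perfect complex $P_1$
that agrees with $P$ off $\V(\p)$, is a module at $\p$, and satisfies
\[
 [P_1]=[P]+n[K]\quad\text{in }K_0(O)
\]
for some integer $n$.

\step{III}{The extension to $X$}
Put $P_2=P_1\oplus(L')^{\oplus n}$ if $n\geq0$, and
$P_2=P_1\oplus K^{\oplus(-n)}$ if $n<0$. By \eqref{eq:relation},
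$[P_2]=[P]$ in $K_0(O)$. So $P_2$ extends to a perfect complex on $X$
by (T1). The extension is supported in $D$, since $D$ contains both
$\Supp P_2$ and $X\setminus O$. It is a module at $\p$. At every other
prime of dimension $j$ we have only added a module to $P$, and at
primes of larger dimension nothing has changed.
\end{proof}

\section{The dimension inequality}\label{sec:dimension}

\subsection{The restriction on dimensions}

The necessity of condition (2) in Theorem~\ref{thm:range} follows from
classical facts. Compare \cite{Fox} and \cite[Appendix~B]{Ma}.

\begin{proposition}\label{prop:necessary}
Let $(R,\m)$ be a Noetherian local ring of dimension $d$. Suppose that
$M$ has finite projective dimension, that $\Supp M\cap\Supp N=\{\m\}$,
and that $\dim M+\dim N>d$. Then $\dim M\leq d-2$.
\end{proposition}

\begin{proof}
If $M$ has grade zero, then $\Supp M=\Spec R$ by a theorem of Auslander
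and Buchsbaum, and $\dim N=0$. If $M$ has grade one, then
$\dim M\leq d-1$, and MacRae's invariant \cite{Mac} is generated by an
element $g\in\m$ with $\V(g)\subseteq\Supp M$. In that case $N/gN$ has
finite length, so $\dim N\leq1$. Both cases contradict the hypothesis.
Hence $M$ has grade at least two.
\end{proof}

\subsection{An isolated singularity}

\begin{theorem}\label{thm:isolated}
For every $d\geq3$ there is a $d$-dimensional normal Gorenstein local
domain with an isolated singularity that has two modules of finite
projective dimension and dimension $d-2$ whose supports meet only in
the closed point.
\end{theorem}

\begin{proof}
Let $R$ be the local ring at the vertex of
\[
 \bigoplus_{n\geq0}\H^0\bigl(\PP^1\times\PP^{d-2},\OO(2n,(d-1)n)\bigr).
\]
This is the section ring of the very ample anticanonical bundle of a
smooth variety. No power of this bundle has intermediate cohomology.
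So $R$ is a normal Gorenstein domain of dimension $d$, regular on its
punctured spectrum.

The fibres over $0,\infty\in\PP^1$ are disjoint. The cones over them are
defined by primes $\p_0,\p_\infty$ of dimension $d-1$ whose sum is
$\m$-primary. Apply Corollary~\ref{cor:punctured}(2) to $R/\p_0$ and to
$R/\p_\infty$.
\end{proof}

\subsection{A complete intersection}

Let $c\geq2$ and $d=c+2$. Choose general bilinear forms $f_1,\dots,f_c$
in $x=(x_0,\dots,x_c)$ and $y=(y_0,\dots,y_c)$, and set
\[
 R=k[x,y]_{(x,y)}/(f_1,\dots,f_c),\qquad D=\V(y),\qquad D'=\V(x).
\]
The closed sets $D$ and $D'$ have dimension $d-1$ and meet only at the
origin.

\begin{theorem}\label{thm:ci}
The ring $R$ is a normal complete intersection domain of dimension $d$
and codimension $c$. It has modules $M$ and $N$ of finite projective
dimension and dimension $d-2$ with $\Supp M\subseteq D$ and
$\Supp N\subseteq D'$.
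\end{theorem}

\begin{proof}
After locating the singularities, we check that
Proposition~\ref{prop:extend} applies to $D$.

\step{I}{The singular locus}
Write the column of equations as $A(x)y$, where $A(x)$ is a
$c\times(c+1)$ matrix of linear forms. Bertini's theorem on
$\PP^c\times\PP^c$ shows that the equations define a smooth scheme of
dimension $d$ away from $D\cup D'$. Since $\dim D=\dim D'<d$, the ring
$R$ is a complete intersection of dimension $d$.

The map $x\mapsto A(x)$ embeds $\PP^c$ as a general linear subspace of
the projective space of matrices. The matrices of rank exactly $c-r$
form a smooth locally closed subscheme of codimension $r(r+1)$, defined
locally by the minors of size $c-r+1$. Bertini's theorem now gives the
following property of the regular ring $T=k[x]_{(x)}=R/(y)$.
\begin{itemize}
\item[($*$)] If $A$ has rank $c-r$ at a nonmaximal prime $\p$ of $T$,
its minors of size $c-r+1$ define a regular quotient of $T_\p$ of
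codimension $r(r+1)$.
\end{itemize}
Let $\Delta\subseteq D$ be the locus where $A$ has rank less than $c$.
Then $\dim\Delta\leq d-3$. Along $D$ the Jacobian matrix of the
equations is $(0\mid A(x))$, so $R$ is regular at the points of
$D\setminus\Delta$. The same statements hold for $D'$. Thus the singular
locus has codimension at least three, and $R$ is a normal domain by
Serre's criterion.

\step{II}{A curve through a given prime}
Let $\p\in D$ have dimension $j$, where $1\leq j\leq d-3$. We also view
$\p$ as a prime of $T$. There it has height $e=d-1-j$, and
$\dim R_\p=e+1$.

Choose $g_1,\dots,g_{e-1}\in\p$ in $T$ successively by prime avoidance,
subject to two conditions. They should be linearly independent in
$\p T_\p/\p^2T_\p$. Also $g_i$ should not vanish on any component of
$\Delta\cap\V(g_1,\dots,g_{i-1})$ that is not contained in $\V(\p)$.
Write $(g)=(g_1,\dots,g_{e-1})$. Every component of $\Delta\cap\V(g)$
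not contained in $\V(\p)$ has dimension at most
\[
 (d-3)-(e-1)=j-1.
\]

The ring $T_\p/(g)$ is a discrete valuation ring. Let $\rr\subset\p$ be
the prime of $R$ with $\rr R_\p=(g,y)R_\p$. It lies in $D$ and has
dimension $j+1$. A prime $\q\supseteq\rr$ of dimension at least $j$ can
lie in $\Delta$ only if $\q=\p$. This proves condition (b) of
Definition~\ref{def:accessible}.

\step{III}{The curve is a set-theoretic complete intersection}
Let $A$ have rank $c-r$ at $\p$. Put $A$ into Smith normal form over
$T_\p/(g)$, and lift the row and column operations to $T_\p$. Then use
the $c-r$ unit entries to clear their rows and columns. This last step
changes nothing modulo $(g)$. After ordering the columns suitably, $A$
becomes the direct sum of an identity matrix and a matrix
\[
 (a_{il})_{1\leq i\leq r,\ 0\leq l\leq r},\qquad
 a_{il}\in(g)T_\p\ \text{ for }l\neq i-1.
\]
The column operations amount to an invertible linear change of the
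variables $y_l$ over $T_\p$. In the new variables, the equations of
$R_\p$ are $y_{r+1}=\dots=y_c=0$ and
\begin{equation}\label{eq:triangular}
 \sum_{l=0}^ra_{il}y_l=0\qquad(1\leq i\leq r).
\end{equation}

The $r(r+1)$ elements $a_{il}$ generate the ideal of minors in ($*$).
They are therefore part of a regular system of parameters of $T_\p$.
Hence those with $l\geq i$ belong to a minimal generating set of
$(g)T_\p$, which has $e-1$ elements. In this set, replace each $a_{ii}$
by $a_{ii}-y_i$, and adjoin $y_0$. The resulting $e$ elements generate
an ideal $J_0\subseteq\rr R_\p$.

Modulo $J_0$, equation \eqref{eq:triangular} reads
\[
 y_i^2+\sum_{1\leq l<i}a_{il}y_l=0.
\]
So $y_1,\dots,y_r$ are successively nilpotent modulo $J_0$, and then so
are the $a_{ii}$. Thus $\sqrt{J_0}=\rr R_\p$, a prime of height $e$.
Since $R_\p$ is Cohen--Macaulay, the $e$ generators form a regular
sequence and $J_0$ is primary. Its contraction $J$ to $R$ satisfies
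condition (a). Hence $\p$ is accessible in $D$.

\step{IV}{The two modules}
The module $T=R/(y)$ has finite projective dimension on
$O=\Spec R\setminus\Delta$. The same holds for $E=T/x_0T$, and $[E]=0$
in $K_0(O)$. By (T1), $E|_O$ extends to a perfect complex over $R$.
This complex is supported in $D$ and is a module outside $\Delta$.

Apply Proposition~\ref{prop:extend} with $j=d-3$. We obtain a module $M$
of finite projective dimension, supported in $D$, that agrees with $E$
at all primes of dimension at least $d-2$. Therefore
$\dim M=\dim E=d-2$. Exchanging $x$ and $y$ gives $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Each of (3) and (4) implies (1), and (1) implies (2) by
Proposition~\ref{prop:necessary}. Assume (2). Since $a+b>d$, we have
$a,b\geq3$ and $d\geq5$. Theorems~\ref{thm:ci} and \ref{thm:isolated}
give (3) and (4) for $a=b=d-2$. Repeated use of
Corollary~\ref{cor:punctured}(2) lowers either dimension to the
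required value without enlarging the supports.
\end{proof}

\begin{remark}
The conclusions of Theorems~\ref{thm:isolated} and \ref{thm:ci} persist
after completion. Although the rings come from graded rings, for
$d\geq5$ the two modules cannot both be graded, by the graded case of
the dimension inequality \cite{PS2}.
\end{remark}

\section{A hypersurface with negative multiplicities}\label{sec:negative}

We prove Theorem~\ref{thm:negative}. Put $y_3=-y_1-y_2$ and
\[
 g=x_1x_2x_3+x_1^m+x_2^m+x_3^m,\qquad f=g-y_1y_2y_3.
\]
Then $R=k[[x_1,x_2,x_3,y_1,y_2]]/(f)$. Let $X=\Spec R$ and let $U$ be
its punctured spectrum.

The formula above for $g$ displays a symmetry, which will produce $N$
from $M$. To construct $M$ we use a second set of coordinates.

\begin{lemma}\label{lem:coordinates}
Let $\n$ be the maximal ideal of $k[[x_1,x_2,x_3]]$. There are power
series $u_i\equiv x_i\pmod{\n^2}$ and a unit $\epsilon$ such that
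\[
 g=u_1u_2u_3+\epsilon\,(u_1+u_2+u_3)^m.
\]
\end{lemma}

\begin{proof}
Put $s=x_1+x_2+x_3$ and $I=(x_2x_3,x_1x_3,x_1x_2)$. Start with
$u_i=x_i$ and $\epsilon=1$. The error is then a form of degree $m$ in
$I$. For $n>m$ we have $x_i^n\equiv x_i^{n-m}s^m\pmod I$, so every form
of degree $n$ lies in $I+(s^m)$.

At any stage, the lowest term of the error has some degree $n\geq m$
and can therefore be written as
\[
 a_1x_2x_3+a_2x_1x_3+a_3x_1x_2+bs^m.
\]
Here the $a_i$ are forms of degree $n-2$, and $b$ is a form of degree
$n-m$, taken to be zero when $n=m$. Replace $u_i$ by $u_i+a_i$ and
$\epsilon$ by $\epsilon+b$. Since $n\geq m\geq4$, the new error lies in
$\n^{n+1}$. The process converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
The proof has four steps.

\step{I}{The singularity is isolated}
Work modulo a prime at which $R$ is singular. The partial derivatives of
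$g$ vanish there, so $x_1x_2x_3=-mx_i^m$ for each $i$. Multiplying these
equations gives $(x_1x_2x_3)^3=-m^3(x_1x_2x_3)^m$. In a local domain
this forces $x_1x_2x_3=0$, because $m>3$. Hence every $x_i$ vanishes.
What remains is a singular point of the reduced plane curve
$y_1y_2y_3=0$, so the prime is $\m$.

\step{II}{A relation among complete intersections}
Take $u_i$ and $\epsilon$ as in Lemma~\ref{lem:coordinates}, and put
$z=u_1+u_2+u_3$ and $q=u_1y_2-u_2y_1$. Thus
\[
 f=u_1u_2u_3-y_1y_2y_3+\epsilon z^m.
\]
Let $\omega$ run over the three roots of $t^3-1$, repeated according to
multiplicity in characteristic three. The scheme $X$ contains the
regular surfaces
\[
 Z_\omega=\V(u_1-\omega y_1,\,u_2-\omega y_2,\,u_3-\omega y_3),\qquad
 Y_i=\V(u_i,y_i,z)\quad(i=1,2,3).
\]
Let $W$ be their union. Consider the modules
\[
 C_0=R/(z,q),\qquad C_i=R/(u_i,y_i)\quad(i=1,2,3).
\]

The quadric $z=q=0$ is the cone over $\PP^1\times\PP^1$, parametrized
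by $u_i=\sigma v_i$ and $y_i=\tau v_i$ with $v_1+v_2+v_3=0$. On it,
$f=v_1v_2v_3(\sigma^3-\tau^3)$. So $C_0$ has support $W$ and cycle
$\sum_\omega Z_\omega+\sum_iY_i$. Modulo $(u_i,y_i)$ we have
$f=\epsilon z^m$, so $C_i$ has cycle $mY_i$. All four modules have
dimension two, and hence are resolved by Koszul complexes.

Since $U$ is regular, $K_0^{W\cap U}(U)$ is the Grothendieck group of
coherent sheaves on $W\cap U$. A closed point of $W\cap U$ is a
principal divisor on one of our regular surfaces, so its class is zero.
Classes in this group are therefore determined by their two-dimensional
cycles. For $E=\bigoplus_\omega\OO_{Z_\omega}^{\oplus m}$ we obtain
\begin{equation}\label{eq:cycle}
 [E]=m[C_0]-[C_1]-[C_2]-[C_3]\quad\text{in }K_0^{W\cap U}(U).
\end{equation}
Koszul complexes have class zero in $K_0(U)$. By
Corollary~\ref{cor:punctured}(1), there is a module $M$ of finite
projective dimension with $M|_U\cong E|_U$.

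\step{III}{The second module}
Let $\zeta$ be a primitive $m$th root of unity. The substitution
\[
 (x_1,x_2,x_3,y_1,y_2)\longmapsto(x_1,\zeta x_2,\zeta^{-1}x_3,y_1,y_2)
\]
fixes $f$ and so defines an automorphism of $X$. Let $N$ and $Z'_\omega$
be the images of $M$ and $Z_\omega$ under it. Then $N$ has finite
projective dimension and agrees on $U$ with
$\bigoplus_\omega\OO_{Z'_\omega}^{\oplus m}$.

Fix one of the surfaces $Z'=Z'_\omega$. Its coordinate ring is
$k[[y_1,y_2]]$, and in this ring
\[
 u_i\equiv\lambda_iy_i\pmod{(y_1,y_2)^2},\qquad
 (\lambda_1,\lambda_2,\lambda_3)=(\omega,\omega\zeta,\omega\zeta^{-1}).
\]
The $\lambda_i$ are distinct and nonzero. The leading form of $z$ is
$(\lambda_1-\lambda_3)y_1+(\lambda_2-\lambda_3)y_2$, which is
proportional to none of $y_1,y_2,y_3$. The leading form of $q$ is
$(\lambda_1-\lambda_2)y_1y_2$. Consequently
\begin{equation}\label{eq:two}
 \ell(C_0\otimes_R\OO_{Z'})=2.
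\end{equation}
In particular $Z'\cap W=\{\m\}$, so the supports of $M$ and $N$ meet
only at $\m$.

In the discrete valuation ring $\OO_{Z'}/(y_i)$, the element $z$ has
order one, as do the two $u_l$ with $l\neq i$. The equation $f=0$ there
reads $u_1u_2u_3=-\epsilon z^m$. So $u_i$ has order $m-2$, and
\begin{equation}\label{eq:mminustwo}
 \ell(C_i\otimes_R\OO_{Z'})=m-2\qquad(i=1,2,3).
\end{equation}

\step{IV}{The intersection multiplicity}
By \eqref{eq:cycle} and (T2),
\[
 [M]=m[C_0]-[C_1]-[C_2]-[C_3]+\beta\quad\text{in }K_0^W(X),
\]
where $\beta$ comes from $K_0^{\{\m\}}(X)$. Since
$W\cap\Supp N=\{\m\}$, the function $\chi^R(-,N)$ is defined and
additive on $K_0^W(X)$.

Let $F$ be a perfect complex with homology of finite length. Tensoring
$F$ with a finite free resolution of $N$ gives
$\chi^R(F,N)=\chi(F)\rank N=0$. So $\beta$ contributes nothing.

For $0\leq i\leq3$, the number $\chi^R(C_i,N)$ is the multiplicity of a
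system of parameters on $N$. By the associativity formula it equals
$m\sum_\omega\ell(C_i\otimes_R\OO_{Z'_\omega})$. Using \eqref{eq:two}
and \eqref{eq:mminustwo}, we conclude that
\[
 \chi^R(M,N)=3m\bigl(2m-3(m-2)\bigr)=3m(6-m).\qedhere
\]
\end{proof}

\section{Modules lying in disjoint cones}\label{sec:cones}

It remains to prove Theorem~\ref{thm:codim}. For graded modules,
Peskine and Szpiro \cite{PS2} read the intersection multiplicity from
the Hilbert series of Tor. Buchweitz and van Straten \cite{BvS} combine
this method with periodicity over a hypersurface. Our modules are not
graded, so we first homogenize them, using a separate variable for each.

\begin{proposition}\label{prop:cones}
Let $S=Q/(f)$, where $Q$ is a standard graded polynomial ring over a
field $k$ and $f$ is a form of degree $e\geq1$. Let $R=S_\m$ be its
localization at the irrelevant ideal, of dimension $d$. If $M$ and $N$
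are nonzero modules of finite projective dimension lying in disjoint
cones, then $\dim M+\dim N\leq d$. If equality holds, then
$\chi^R(M,N)>0$.
\end{proposition}

\begin{proof}
Choose a finite set of generators of $M$, and let $M_0$ be the
$S$-submodule they generate. The associated primes of $M_0$ lie in $\m$,
so $\dim M_0=\dim M$. Let $F_n\subseteq M_0$ be the span of the
generators over $S_{\leq n}$, and put
\[
 \mathcal M=\bigoplus_{n\geq0}F_nw^n.
\]
This is a finitely generated graded $S[w]$-module, on which $w$ has
degree one and a form $s\in S_i$ acts as $sw^i$. It has dimension
$\dim M+1$, and every homogeneous ideal that kills $M$ kills
$\mathcal M$. The element $w-1$ is regular on it, with quotient $M_0$.

After inverting $w$, the module $\mathcal M$ becomes $M_0[w^{\pm1}]$,
twisted by an automorphism of $S[w^{\pm1}]$ that preserves the ideal
generated by $\m$. So $\mathcal M$ has projective dimension at most $d$
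at every prime of $S[w]$ that contains $\m$ but not $w$.

Construct $N_0$ and an $S[w']$-module $\mathcal N$ in the same way from
$N$, and set
\[
 T_i=\Tor_i^S(\mathcal M,\mathcal N)
    =\Tor_i^{S[w,w']}(\mathcal M[w'],\mathcal N[w]).
\]
The cones are disjoint, so a power of $\m$ kills $T_i$. Thus $T_i$ is a
finitely generated graded module over $k[w,w']$. For $i>d$ it vanishes
after inverting either $w$ or $w'$, and so has finite length. Since
$\Tor_i^Q(\mathcal M,\mathcal N)=0$ for $i\gg0$, the change of rings
sequence gives $T_{i+2}\cong T_i(-e)$ for $i\gg0$.

Write $H(-)$ for the Hilbert series in a variable $t$. A minimal graded
free resolution of $\mathcal M$ over $S$ gives
\[
 \frac{H(\mathcal M)H(\mathcal N)}{H(S)}=\sum_{i\geq0}(-1)^iH(T_i).
\]
By periodicity, the terms with $i>d$ sum to a polynomial divided by
$1-t^e$. Hence the right side has a pole of order at most two at $t=1$,
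and the coefficient of $(1-t)^{-2}$ is
\[
 \rho=\sum_i(-1)^i\rank_{k[w,w']}T_i.
\]
The left side is $(1-t)^{-(\dim M+\dim N+2-d)}$ times a rational
function with positive value at $t=1$. This proves the inequality, and
shows that $\rho>0$ when equality holds.

Finally, after inverting $ww'$, the complex
$\mathcal M\lotimes_S\mathcal N$ is perfect over
$k[w^{\pm1},w'^{\pm1}]$. Its derived fibres therefore all have Euler
characteristic $\rho$. The fibre at $w=w'=1$ is $M_0\lotimes_SN_0$, so
$\rho=\chi^R(M,N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
The case $c=1$ of (1) is Proposition~\ref{prop:cones}. Let $c\geq2$,
and write $R=Q_\m/(f_1,\dots,f_c)$ with the $f_i$ a regular sequence of
forms. The modules $M$ and $N$ have finite projective dimension over
both $R_1=Q_\m/(f_1)$ and $R_2=R_1/(f_2)$. The exact sequence
\[
 \cdots\longrightarrow\Tor^{R_2}_{i-1}(M,N)\longrightarrow
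 \Tor^{R_1}_i(M,N)\longrightarrow\Tor^{R_2}_i(M,N)\longrightarrow
 \Tor^{R_2}_{i-2}(M,N)\longrightarrow\cdots
\]
has only finitely many nonzero terms, and it gives $\chi^{R_1}(M,N)=0$.
By Proposition~\ref{prop:cones}, $\dim M+\dim N<\dim R_1=d+c-1$.

For (2), take the ring and modules of Theorem~\ref{thm:ci}, where
$d=c+2$. The modules are killed by powers of $(y)$ and $(x)$,
respectively, so they lie in disjoint cones. We have
\[
 \dim M+\dim N=2d-4=d+c-2,\qquad
 \dim M+\dim R/(x)=2d-3=d+c-1.\qedhere
\]
\end{proof}

\end{document}
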